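# Transience of random walks in degenerate random environments with many mean directions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a nearest-neighbour random walk in an i.i.d. random environment on $\mathbb Z^d$ is transient, unless it gets stuck on a finite set, as soon as $N$ of the possible steps have mean probability at least $\exp(-N^c)$ for one sufficiently large $N$. Here $c>0$ is an absolute constant. Only the mean of the environment enters this condition: no ellipticity, symmetry or smallness of the disorder is assumed. In particular, every environment with ellipticity constant $\kappa$ is transient in dimension $d\ge (C\log(1/\kappa))^C$. Under the same hypotheses, the sequence of distinct sites visited satisfies a law of large numbers and an invariance principle.

## 1. Introduction

We ask what the mean of an i.i.d. random environment can tell us about the transience of the random walk in it (RWRE). Some steps may be forbidden, and the disorder may be arbitrarily strong. The following example shows the kind of model we can treat.

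**Example 1.1.** Take any i.i.d. environment on $\mathbb Z^3$ in which the walker does not get stuck, and fill $\mathbb Z^d$ with independent parallel copies of it. Now modify each site independently with probability $\delta$. At a modified site, choose an axis $j\in\{4,\dots,d\}$ uniformly and allow only the steps $e_j$ and $-e_j$, with probabilities $U$ and $1-U$. The variables $U\in(0,1)$ are i.i.d., with any law.

For small $\delta$ the walker explores a large part of each copy that it enters, and it is not known whether the walk in a single copy is transient. The transverse coordinates are not an ordinary random walk, since the walker can find the same modified site many times. Nevertheless there is an absolute constant $C$ such that, for $d\ge (C\log(2/\delta))^C$ and whatever the other ingredients,

- (i) the walk is transient almost surely;
- (ii) its $k$th distinct site $Z_k$ satisfies $Z_k/k\to v$ for a deterministic $v$;
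- (iii) the fluctuations of $Z_k$ around $kv$ are Brownian.

The question of whether RWRE is always transient for $d\ge3$ goes back to Kalikow [12]. Apart from directionally transient walks, the positive answers that we know of need special structure or weak disorder. They cover balanced environments [9], Dirichlet environments [15], and small perturbations of simple random walk with a symmetric law [5, 1]. They also cover models in which several coordinates perform an ordinary random walk, whose cut times can then be used. That idea is due to Bolthausen, Sznitman and Zeitouni [4], and Holmes and Salisbury [10] apply it to their degenerate orthant model in $d\ge6$. See [3] for balanced degenerate environments. Recent preprints address the directional 0–1 law, the law of large numbers and ballisticity [11, 13, 14], but they do not decide transience when the speed is zero.

Our proof is an induction on a bound for transition probabilities, with a capacity estimate used to escape from the past. Schemes of this type were developed by Elboim and Sly [7] for the interchange process, and by Elboim and Kozma [6] for weakly once-reinforced random walk. Here the interaction with the past is not small: a walker that meets its own trace can be carried back along all of it.

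In Section 1.1 we state the results. Section 2 divides $\mathbb Z^d$ into layers from which the exit direction is unpredictable, and sets up the induction. Section 3 shows that the walk cannot stay for long near a finite set of layers. Section 4 describes typical stretches of the walk, and Section 5 completes the induction by showing that such stretches are not retraced. The theorems are deduced in Section 6.

### 1.1. The model

Let $\mathcal E=\{\pm e_1,\dots,\pm e_d\}$, and let $\omega=(\omega_x)_{x\in\mathbb Z^d}$ be i.i.d. probability vectors on $\mathcal E$. Given $\omega$, the walk $X$ steps from $x$ to $x+e$ with probability $\omega_x(e)$. Write $\mathbb P^y_\omega$ for its law started from $y$, and $P_y$ for the average of this law over $\omega$. Put $P=P_o$, where $o$ is the origin. Throughout, $|\cdot|$ is the $\ell^1$ norm. The *mean step law* is
$$p(e)=E[\omega_o(e)].$$

We assume that
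$$\text{there is an orthogonal set }V\subset\mathcal E\text{ such that, a.s., }\omega_o(e)>0\text{ for some }e\in V. \tag{1.1}$$
By [10, Theorem 1.2], the walk a.s. visits infinitely many sites if (1.1) holds, and a.s. visits finitely many otherwise. So (1.1) is necessary for transience. It holds for every elliptic environment.

**Theorem 1.2.** *There are absolute constants $c>0$ and $N_0$ with the following property. Assume (1.1), and assume that*
$$\text{for some }N\ge N_0,\text{ at least }N\text{ directions }e\text{ satisfy }p(e)\ge\exp(-N^c). \tag{1.2}$$
*Then, $P$-almost surely, every site is visited only finitely often.*

Taking $N=d$ gives the following.

**Corollary 1.3.** *Let $d\ge N_0$ and assume (1.1). If every coordinate axis contains a direction with $p(e)\ge\exp(-d^c)$, then the walk is transient.*

This covers all uniformly elliptic environments with ellipticity constant at least $\exp(-d^c)$. It also covers, for large $d$, all laws satisfying (1.1) that are invariant under permutations of the coordinates.

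**Theorem 1.4.** *Assume (1.1) and (1.2), and let $Z_0,Z_1,\dots$ be the distinct sites in the order visited. There are a deterministic $v\in\mathbb R^d$ and a nonzero covariance matrix $\Sigma$ such that $Z_k/k\to v$ almost surely and, under $P$,*
$$\big(k^{-1/2}(Z_{\lfloor kt\rfloor}-ktv)\big)_{t\ge0}$$
*converges in law to Brownian motion with covariance $\Sigma$.*

We count time by distinct sites because our hypotheses place no bound on the time spent in finite traps.

These results fall short of a full answer to Kalikow's question. They say nothing in low dimensions, nor when the ordered values of $p$ decay geometrically. What they show is that, in any counterexample, the $N$th largest value of $p$ must be below $\exp(-N^c)$ for every $N_0\le N\le 2d$.

## 2. Layers and cuts

Assume (1.1) and (1.2), with $c=10^{-6}$. Put
$$K=\lceil N^c\rceil,\qquad \kappa=e^{-K},\qquad \varepsilon=K^{-10^5},\qquad n_0=K^{10^4}.$$
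By the choice of $N_0$, we may assume that $K$ exceeds any given absolute constant. We do so without further comment.

Call an axis *active* if it contains a direction with $p(e)\ge\kappa$. There are at least $N/2>2K/\varepsilon+1$ active axes.

For a set $I$ of axes, the cosets of $\mathbb Z^I$ are called *layers*. We identify them with the points of $\mathbb Z^{I^c}$. Let $\nu(I)$ be the expected number of distinct sites that the walk visits in its initial layer before first leaving it. Let $\pi_I$ be the law of the step by which it leaves.

**Lemma 2.1.** *If $I$ omits an active axis, then $\nu(I)\le1/\kappa$ and the walk a.s. visits infinitely many layers. There is such an $I$ with $\pi_I(e)\le\varepsilon$ for all $e$.*

*Proof.* Choose $e\perp\mathbb Z^I$ with $p(e)\ge\kappa$. Whatever the past, the first departure from a new site has law $p$. This gives $\nu(I)\le1/\kappa$. It also shows that if infinitely many sites of a layer $x$ are visited, then a.s. the same holds for $x+e$. Since infinitely many sites are visited, so are infinitely many layers.

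Start with $I=\varnothing$. If $\pi_I(e)>\varepsilon$ for some $e$, add the axis of $e$ to $I$, obtaining $I'$. On leaving $\mathbb Z^I$ by the step $e$, the walk enters an unexplored copy of $\mathbb Z^I$ inside $\mathbb Z^{I'}$. Hence $\nu(I')\ge(1+\varepsilon)\nu(I)$. As $1\le\nu\le e^K$ while an active axis is omitted, the procedure stops after at most $2K/\varepsilon$ additions. ∎

Fix such an $I$ from now on.

Give each site a stack of steps, i.i.d. with law $\omega_x$ given $\omega$, and let the walk use the $k$th entry at its $k$th departure. The stacks are i.i.d. under $P$. A *mark* is a family of such stacks indexed by $\mathbb Z^I$. Let $(\xi_j)_{j\in\mathbb Z}$ be i.i.d. marks.

The walk $X^i$ starts at $o$. Each time it enters a new layer, including the first, it fills that layer with the next mark from $\xi_i,\xi_{i+1},\dots$, centred at the site of entry. Every $X^i$ has law $P$. We use the following notation.

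- $x^i_j$ is the layer to which $X^i$ gives the mark $\xi_j$, and $j$ is its *index*. Thus $x^i_i=0$, and $x^i_j$ is a function of $\xi_i,\dots,\xi_{j-1}$.
- $X=X^0$, $x_j=x^0_j$, and $\tau_j$ is the time at which $X$ first enters $x_j$.
- $\mathcal F_j=\sigma(\xi_0,\dots,\xi_{j-1})$.
- $\eta_j$ is the step by which $X^j$ first leaves its initial layer. It is a function of $\xi_j$, and has law $\pi_I$.

If $\eta_i,\dots,\eta_{k-1}$ lie on distinct axes, then
$$x^i_u=\eta_i+\dots+\eta_{u-1}\qquad(i\le u\le k). \tag{2.1}$$
The probability that $v$ given variables $\eta_j$ fail to lie on distinct axes is at most $v^2\varepsilon$.

For $i\le j\le k$, call $j$ a *cut of $X^i$ up to $k$* if $X^i$ visits no layer of index less than $j$ between its first entries to $x^i_j$ and $x^i_k$. From its entry to $x^i_j$, the walk $X^i$ is a translate of $X^j$, up to and including its first step into an earlier layer. So $j$ is a cut up to $k$ exactly when
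$$x^i_j+x^j_u\notin\{x^i_i,\dots,x^i_{j-1}\}\qquad(j\le u\le k).$$
In that case $x^i_u=x^i_j+x^j_u$ for $j\le u\le k$, and $X^i$ and $X^j$ have the same cuts up to $k$ in $[j,k]$.

Our main estimate concerns
$$f(u)=\sup_y P(|x_u-y|\le1).$$

**Proposition 2.2.** *$f(u)\le u^{-K}$ for all $u\ge2K$.*

We prove this by induction, starting as follows.

**Lemma 2.3.** *Proposition 2.2 holds for $u<n_0$.*

*Proof.* We may assume $|y|\le u+1$. For $0\le j<u$, consider two events:

- (a) $X$ has used the axis of $\eta_j$ by time $\tau_j$, or $y$ has a nonzero coordinate on that axis;
- (b) $X^{j+1}$ has used that axis by the time it enters $x^{j+1}_u$.

The first use of an axis outside $I$ always enters a new layer. So (a) has conditional probability at most $4u\varepsilon$ given the earlier marks, and (b) has conditional probability at most $2u\varepsilon$ given the later marks.

If neither occurs, then $x_u$ has coordinate $\pm1$ on this axis and $y$ has coordinate $0$. Thus $|x_u-y|\le1$ requires one of (a), (b) to occur for at least $(u-1)/2$ indices. Hence
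$$f(u)\le 2\cdot 2^u(4u\varepsilon)^{(u-1)/2}\le u^{-K}.\qquad∎$$

**From here to the end of Section 5, fix $n\ge n_0$ and assume that $f(u)\le u^{-K}$ for $2K\le u<n$.** In particular,
$$\sum_{r<u<n}f(u)\le r^{1-K}\qquad(r\ge2K). \tag{2.2}$$

## 3. Escape from a finite set of layers

The next lemma replaces the last-exit formula, which is not available under $P$. We will apply it by decomposing a path at the first point, in a prescribed order, that it visits. Compare the counting of cutpoints in [2].

**Lemma 3.1.** *Let $\Gamma$ be $\{0\}$ or $\mathbb Z^I$. Let $z_0,\dots,z_B$ lie in distinct cosets of $\Gamma$, and let $F_0,\dots,F_B$ be measurable sets of paths, invariant under translation by $\Gamma$. Let $Y\subset\{z_0,\dots,z_B\}$ and $R\ge1$.*

*Suppose that for each $y\in Y$ the following has $P_y$-probability at least $1/4$: for some $j$, one of the first $R$ distinct sites lies in $z_j+\Gamma$, and the path from its first visit to that site onwards belongs to $F_j$. Then*
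$$\sum_jP_{z_j}(F_j)\ge\frac{|Y|}{64R^3}.$$

*Proof.* Let $h(y,z)$ be the $\mathbb P^y_\omega$-probability that $z$ is among the first $R$ distinct sites. Put $M(z)=\sum_{y'}h(y',z)$.

Run walks from $y$ and $y'$, independently given $\omega$, and let $S,S'$ be their sets of first $R$ distinct sites. Disjoint paths use independent parts of the environment. So the probability that $S\cap S'=\varnothing$ is the same as for walks in independent environments. In that setting, the sum over $y'$ of the probability of an intersection is at most $R^2$. Therefore
$$\sum_zE[h(y,z)M(z)]=\sum_{y'}E|S\cap S'|\le R^3. \tag{3.1}$$

By the strong Markov property in a fixed environment,
$$\frac{|Y|}4\le E\sum_{y\in Y}\sum_j\sum_{z\in z_j+\Gamma}h(y,z)\,\mathbb P^z_\omega(F_j).$$
Put $\Lambda=8R^3$. By (3.1), the terms with $M(z)>\Lambda$ contribute at most $|Y|/8$. By translation invariance along $\Gamma$, the remaining terms contribute
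$$\sum_jE\Big[\sum_{y\in Y+\Gamma}h(y,z_j)\,\mathbb P^{z_j}_\omega(F_j)\,\mathbf 1_{\{M(z_j)\le\Lambda\}}\Big]\le\Lambda\sum_jP_{z_j}(F_j).\qquad∎$$

For $B\ge1$ put $r(B)=\max(2K,\lceil B^{3/K}\rceil)$. Then
$$(B+1)^2\,r(B)^{1-K}\le\tfrac1{20}. \tag{3.2}$$
If $r(B)>K^3$ then $B>K^{K/2}$, and consequently
$$\max\big(r(B),1/\kappa\big)\le B^{1/10^4}. \tag{3.3}$$
Thus, by the time $r(B)$ is too large for (2.1) to be useful, powers of $1/\kappa$ are harmless. This is the reason for taking $K=\log(1/\kappa)$.

Let $R_u$ be the number of distinct sites visited by time $\tau_u$.

**Lemma 3.2.** *If $1\le u\le K^3$ then $P(R_u>50u/\kappa)\le1/20$. If $K^3<u\le n$ then $P(R_u>(u/\kappa)^{10})\le e^{-u}$.*

*Proof.* When (2.1) applies, $R_u-1$ is a sum of $u$ variables of mean $\nu(I)\le1/\kappa$. The first claim follows from Markov's inequality.

For the second we use induction on $u$. Let $r=r(u)<u$. Set $R=\lceil50r/\kappa\rceil$ if $r\le K^3$, and $R=\lceil(r/\kappa)^{10}\rceil$ otherwise. Then $P(R_r>R)\le1/20$. Put $T=\lfloor(u/\kappa)^{10}\rfloor-R$. In both cases, using (3.3) in the second, we have $T\ge128uR^5$.

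Let $z_0,\dots,z_{T-1}$ be distinct sites lying in a set $\mathcal L$ of at most $u$ layers. Let $F_j$ be the event that a path, within its first $R$ distinct sites and before visiting any of $z_0,\dots,z_{j-1}$, reaches a layer containing none of $z_0,\dots,z_j$.

The walk from any $z_i$ leaves $\mathcal L$ within its first $R$ distinct sites with probability at least $1-1/20-uf(r)\ge1/4$. When it does, take the least $j$ such that it visits $z_j$ before leaving $\mathcal L$. Its path from the first visit to $z_j$ belongs to $F_j$. Lemma 3.1, with $\Gamma=\{0\}$, gives
$$\sum_{j<T}P_{z_j}(F_j)\ge T/(64R^3)\ge2uR^2. \tag{3.4}$$

Now take $z_j=Z_j$, and say that trial $j$ succeeds if the path from the first visit to $Z_j$ belongs to $F_j$. Given the past, this has probability $q_j=P_{z_j}(F_j)$, because the walk sees unexplored environment until it returns to an earlier site. The trial is decided by the first visit to $Z_{j+R}$. So, along each residue class modulo $R$,
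$$\exp\Big(\tfrac12\sum q_j-\#\{\text{successes}\}\Big)$$
is a supermartingale.

Suppose that $R_u>(u/\kappa)^{10}$. Successes in one class produce distinct new layers, so each class has at most $u$ successes among $j<T$. By (3.4), some class has $\sum q_j\ge2uR$. This has probability at most $Re^{u-uR}\le e^{-u}$. ∎

Call a layer $y$ *free* for a set $A$ of layers if
$$P(y+x_u\in A\text{ for some }0\le u<n)\le\tfrac12 .$$
Few layers fail to be free:
$$\text{if }\rho\ge2K\text{ and }|A|\rho^{1-K}\le\tfrac14,\text{ then at most }4(\rho+1)|A|\text{ layers are not free for }A. \tag{3.5}$$
Indeed, by (2.2), from such a layer $A$ is hit at some $u\le\rho$ with probability at least $1/4$. The sum of these probabilities over all $y$ is at most $(\rho+1)|A|$.

**Lemma 3.3.** *Let $z_0,\dots,z_B$ be distinct layers, with $1\le B\le n$, and put $A_j=\{z_0,\dots,z_{j-1}\}$. Suppose that $m$ of $z_\sigma,\dots,z_B$ are free for $A_\sigma$. If $q_j=P(z_j+x_u\notin A_j\text{ for all }u<n)$, then*
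$$\sum_{j=\sigma}^Bq_j\ge\frac m{\max(K^4,B^{1/100})}-1 .$$

*Proof.* Let $r=r(B)$, and define $q_j'$ like $q_j$ but with $u\le r$. By (2.2) and (3.2), $\sum_j(q_j'-q_j)\le1$. So it suffices to bound $\sum q'_j$.

Let $y$ be one of the free layers. With probability at least $1/2-1/20$,
$$y+x_u\notin A_\sigma\quad(u\le r),\qquad y+x_u\notin A_{B+1}\quad(r<u\le2r). \tag{3.6}$$
On this event, let $j$ be least such that $z_j=y+x_u$ for some $u\le2r$. Then $j\ge\sigma$ and $u\le r$. Moreover, the first $r+1$ distinct layers visited from the time of entry to $z_j$ avoid $A_j$.

Suppose first that $r\le K^3$. With probability at least $1/4$, (3.6) holds and $\eta_0,\dots,\eta_{2r-1}$ lie on distinct axes. By (2.1) and the independence of the $\eta_i$,
$$\tfrac14\le\sum_{j\ge\sigma}\sum_{u\le r}P(y+\eta_0+\dots+\eta_{u-1}=z_j)\,q_j' .$$
Summing over $y$ gives $\sum q_j'\ge m/(4r+4)\ge m/K^4$.

Suppose next that $r>K^3$, and put $R=\lceil(r/\kappa)^{10}\rceil$. By Lemma 3.2, with probability at least $1/4$ both (3.6) and $R_r\le R$ hold. Apply Lemma 3.1 with $\Gamma=\mathbb Z^I$. For $j\ge\sigma$ let $F_j$ be the event that the first $r+1$ layers avoid $A_j$, and for $j<\sigma$ let $F_j$ be empty. This gives $\sum q_j'\ge m/(64R^3)$, and $64R^3\le B^{1/100}$ by (3.3). ∎

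**Proposition 3.4.** *Let $K^{10}\le m\le B\le\min(n,m^{10})$, and let $\sigma\ge1$ be a stopping time for $(\mathcal F_j)$. Let $\sigma'$ be the first index such that $m$ of $x_\sigma,\dots,x_{\sigma'}$ are free for $\{x_0,\dots,x_{\sigma-1}\}$. Then*
$$P\big(\sigma'\le B,\text{ and no }j\in[\sigma,\sigma']\text{ is a cut of }X\text{ up to }n\ \big|\ \mathcal F_\sigma\big)\le m^{-K/6}.$$

*Proof.* Put $r=\lfloor m^{1/5}\rfloor$, and say that trial $j$ succeeds if $j$ is a cut up to $j+r$. This event belongs to $\mathcal F_{j+r}$. Given $\mathcal F_j$, its probability is at least the number $q_j$ of Lemma 3.3, computed for the layers $x_0,\dots,x_j$.

If $\sigma'\le B$, then $\sum_{j=\sigma}^{\sigma'}q_j\ge m^{3/5}-1$. So some residue class modulo $r$ has sum at least $m^{2/5}-1$. Along each class, the product of the factors $e^{q_j}\mathbf 1_{\{j\text{ fails}\}}$ is a supermartingale. Hence the conditional probability that $\sigma'\le B$ and all these trials fail is at most $r\exp(1-m^{2/5})\le m^{-K}$.

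By (2.2), the conditional probability that some $j\in[\sigma,B]$ succeeds but is not a cut up to $n$ is at most $B^2r^{1-K}$. The two bounds sum to at most $m^{-K/6}$. ∎

## 4. Properties of typical stretches

All indices in this section lie in $[0,n]$. Put $L=K^{12}$.

**Lemma 4.1.**

1. *Let $K^{11}\le v\le t$. With probability at least $1-v^{-K/8}$, every $X^i$ with $0\le i\le t-v$ has a cut up to $n$ in $(t-v,t]$.*
2. *If $i\le h$ and $v\ge L$, then $\sup_yP(|x^i_{h+v}-x^i_h-y|\le1)\le v^{-K/9}$.*

*Proof.* Let $K^{11}\le b\le n$. Apply Proposition 3.4 with $\sigma=1$, $B=b$ and $m=\lceil b/2\rceil$. By (3.5) we have $\sigma'\le b$. So $X$ has no cut up to $n$ in $[1,b]$ with probability at most $b^{-K/7}$.

If the conclusion of (1) fails for $X^i$, let $j\le t-v$ be its last cut up to $n$ in $[i,t]$. Then $X^j$ has no such cut in $(j,t]$. Sum the preceding bound over $b=t-j\ge v$.

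For (2), by (1) there is a cut $j\in(h,h+v/2]$, except with probability $\lfloor v/2\rfloor^{-K/8}$. The increment is then $(x^i_j-x^i_h)+x^j_{h+v}$. For fixed $j$ these two terms are independent. Sum $f(h+v-j)$ over $j$. ∎

Call $t$ a *gate of range $w$* if, for every $i\in[t-w,t]$,
$$x^i_{t+1}-x^i_t=\eta_t\quad\text{and}\quad t+1\text{ is a cut of }X^i\text{ up to }k, \tag{4.1}$$
with $k=t+w+1$. This event depends only on $\xi_{t-w},\dots,\xi_{t+w}$.

**Lemma 4.2.** *Let $L\le w\le n/3$. Then $t$ is a gate of range $w$ with probability at least $1-K^{-100}$. The probability that it is such a gate, but (4.1) fails with $k=n$ for some $i\in[0,t]$, is at most $2w^{-K/8}$.*

*Proof.* By Lemma 4.1(1), at a cost of $L^{-K/8}$ we need only check (4.1) for $i\in(t-L,t]$. If $\eta_{t-L},\dots,\eta_{t+L}$ lie on distinct axes, then (4.1) holds for these $i$ with $k=t+L+1$, by (2.1). By (2.2), one of these cuts is destroyed later with probability at most $L^2L^{1-K}$. The total is at most $L^{-K/8}+(2L+1)^2\varepsilon+L^{3-K}\le K^{-100}$.

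For the second claim, reduce in the same way to $i\in[t-w,t]$, at a cost of $w^{-K/8}$. A later destruction of these cuts costs $(w+1)^2w^{1-K}$. ∎

Until Section 6, gates have range $w=\lfloor n^{1/40}\rfloor$, and we put $\ell=w^2$.

Call an interval $[\alpha,\beta]$ *clean* if, for every gate $t$ with $[t-w,t+w+1]\subset[\alpha,\beta]$, property (4.1) holds with $k=\beta$ for all $i\in[\alpha,t]$. This event depends only on $\xi_\alpha,\dots,\xi_{\beta-1}$. Subintervals of clean intervals are clean. By Lemma 4.2, an interval fails to be clean with probability at most $n^{-K/350}$.

Across a clean interval we have a much stronger bound than the induction hypothesis.

**Lemma 4.3.** *If $\beta-\alpha\ge\ell$, then $\sup_yP\big([\alpha,\beta]\text{ is clean},\ |x^\alpha_\beta-y|\le1\big)\le n^{-2K}$.*

*Proof.* Put $k=300K$. From each axis outside $I$ keep a direction of larger $\pi_I$-mass. Since $\pi_I\le\varepsilon$, the directions kept contain disjoint classes $S_1,\dots,S_k$, each of mass at least $1/(4k)$. Define $\phi(x)\in\mathbb Z^k$ by $\phi_j(x)=\sum_{e\in S_j}x\cdot e$. Then $\phi$ sends each element of $S_j$ to the $j$th unit vector, and $|\phi(x)|\le|x|$.

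Consider the indices $t=\alpha+3wi$, for $1\le i\le w/4$. We generate each of their marks as follows. Sample a coin with probability $1/4$ of heads, a uniform label $U_t\in\{1,\dots,k\}$, and $k$ marks, the $j$th conditioned to have its exit step in $S_j$. On heads, use mark number $U_t$. On tails, sample from the residual law that makes the overall distribution correct.

Call $t$ *switchable* if its coin shows heads and $t$ is a gate for each of the $k$ choices of mark. These events are independent of each other and of the labels. By Lemma 4.2, each has probability at least $\frac14(1-4k^2K^{-100})\ge\frac15$. So the number $J$ of switchable indices is at least $w/40$, except with probability at most $n^{-3K}$.

Condition on everything except the labels of the switchable indices. If $[\alpha,\beta]$ is clean, then
$$x^\alpha_\beta=Z+\sum_{t\text{ switchable}}\eta_t .$$
Here $Z$ is the sum of the displacements of the walks restarted at $\alpha$ and just after each switchable index, each run to the next switchable index or to $\beta$. It is determined by the conditioning.

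The image of the last sum under $\phi$ is multinomial, with $J$ trials and $k$ equally likely classes. Representing it by conditioned Poisson variables shows that its atoms are at most $3\sqrt J(k/J)^{k/2}$. For $w/40\le J\le w$, this bound multiplied by $2k+1$ is less than $\frac12n^{-2K}$. ∎

Let $g(z)=P(x_u=z\text{ for some }0\le u<n)$, and define
$$D_v=\Big\{z:g(z)>\frac1{8(1+v)^2}\Big\},\qquad D=\{z:g(z)>n^{-2}\}.$$
Since $\sum_zg(z)\le n$, we have $|D|\le n^3$. The sets $D_v$ increase with $v$, and $D_v\subset D$ for $v\le10\ell$. We also have
$$|D_v|\le v^5\quad(v\ge L),\qquad D_v=\{0\}\quad(v\le L+1). \tag{4.2}$$
For the first bound, argue as for (3.5), with $\rho=16(1+v)^2$. For the second, let $z\ne0$. To reach $z$ at some $u\le L$ we need $|z|\le L$, and then either a repeated axis or $\eta_0\cdot z\ne0$. So $g(z)\le L^2\varepsilon+2L\varepsilon+L^{1-K}$.

Given $t$, define the *halos*
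$$H_h=x^{t-12\ell}_h-D_{|h-t|},\qquad |h-t|\le10\ell .$$
Call $t$ *nice* if it is a gate and
$$\operatorname{dist}(H_h,H_{h'})\ge2\quad\text{whenever }h\le t+1\le h'\text{ and }h'-h\ge2. \tag{4.3}$$
This event depends only on the marks with indices in $[t-12\ell,t+10\ell]$.

**Lemma 4.4.** *An index is nice with probability at least $9/10$.*

*Proof.* By Lemma 4.1(2) and (4.2), the probability that (4.3) fails for a pair with $h'-h>L$ is at most $\sum_{s>L}(s+1)^{11}s^{-K/9}$.

The halos in the remaining pairs are single points. Suppose that $X^{t-12\ell}$ has a cut up to $n$ in $(t-3L,t-2L]$, and that $\eta_{t-3L},\dots,\eta_{t+3L}$ lie on distinct axes. Then by (2.1) these points are at distance exactly $h'-h$. Lemmas 4.1(1) and 4.2 bound the remaining probabilities. ∎

## 5. The induction step

Put $m=\lceil n^{1/10}\rceil$ and $W=30\ell(800m+1)\le n^{1/5}$. A *stretch* is an interval $[s,s+W]\subset[0,n]$. Its *candidates* are the indices
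$$t_i=s+W-30\ell i,\qquad1\le i\le800m .$$
We divide them into 200 consecutive groups of $4m$.

Call a stretch *good* if

- (G1) it is clean;
- (G2) each interval $[a,a+\ell)$ in it contains a gate $t$, together with $[t-w,t+w+1]$;
- (G3) each group contains at least $3m$ nice candidates.

Goodness depends only on $\xi_s,\dots,\xi_{s+W-1}$. Gates spaced $3w$ apart are independent, and so is the niceness of different candidates. So a stretch fails to be good with probability at most $n^{-K/400}$.

Say that $X$ *follows* the stretch if $s$ is a cut of $X$ up to $s+W$.

**Lemma 5.1.** *With probability at least $1-n^{-2K}$, the walk follows a good stretch.*

*Proof.* Let $a_q=\lceil n^{1/3+q/3000}\rceil$ for $0\le q\le1000$. Apply (3.5) with $\rho=\lceil n^{1/5000}\rceil$. It shows that at least $m$ of the layers with indices in $[a_q,a_{q+1}/2]$ are free for $\{x_0,\dots,x_{a_q-1}\}$.

Condition on $\mathcal F_{a_q}$. By Proposition 3.4, one of these indices is a cut up to $n$, except with probability $m^{-K/6}$. All stretches starting at these indices are good, except with probability $n^{1-K/400}$.

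So, with conditional probability at least $1-n^{-K/450}$, the walk follows a good stretch contained in $[a_q,a_{q+1}]$. This event belongs to $\mathcal F_{a_{q+1}}$. Multiply the failure probabilities over $q$. ∎

We now discard two unlikely events. Let
$$\mathcal D=\{z-z'+e:\ z,z'\in D,\ |e|\le1\},$$
a symmetric set containing $D$ and $-D$. Let $\mathcal C$ be the event that there are $0\le h\le\alpha$ and $\alpha+\ell\le\beta\le u\le n$ such that $[\alpha,\beta]$ is clean and
$$(x_\alpha-x_h)+x^\alpha_\beta+x^\beta_u\in\mathcal D .$$
The three terms depend on disjoint sets of marks. So Lemma 4.3 gives $P(\mathcal C)\le(n+1)^4n^6n^{-2K}$.

Call $t$ *reversible* if $-\eta_t$ is one of the first two distinct directions in which $X^{t+1}$ leaves its initial layer. Given all marks after $t$, this has probability at most $2\varepsilon$. Let $\mathcal R$ be the event that some group of some stretch contains $m$ reversible candidates. Conditioning on the marks in decreasing order of index gives
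$$P(\mathcal R)\le200n\,2^{4m}(2\varepsilon)^m\le n^{-2K}.$$

In the next two lemmas, assume that $X$ follows a good stretch $[s,s+W]$ and that $\mathcal C$ does not occur. Write $\bar X_\theta$ for the layer occupied at time $\theta$.

**Lemma 5.2.** *Let $[a,a+3\ell]\subset[s,s+W]$ and $\tau_{s+W}\le\theta\le\tau_n$. Suppose that no layer of index at most $a+3\ell$ is visited during $[\tau_{s+W},\theta)$. Let $z$ be $\bar X_\theta$, or any $x_u$ with $u>a+3\ell$ and $\tau_u\le\theta$. Then $z-x_h\notin\mathcal D$ for all $h\le a$.*

*Proof.* By (G2), choose gates $\alpha-1\in[a,a+\ell)$ and $\beta-1\in[a+2\ell,a+3\ell)$. By (G1), the interval $[\alpha,\beta]$ is clean, and $\alpha$ and $\beta$ are cuts of $X$ up to $s+W$.

So no layer of index less than $\beta$ is visited during $[\tau_\beta,\theta)$, and on $[\tau_\beta,\theta]$ the walk is a translate of $X^\beta$. Hence $z=x_\alpha+x^\alpha_\beta+x^\beta_{u'}$ for some $u'\le n$. Now use that $\mathcal C$ does not occur. ∎

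Let $\lambda_0=\tau_{s+W}$. For $i\ge1$, let $\lambda_i$ be the first time after $\lambda_0$ at which the walk is in a layer of index at most $t_i$. The next lemma says that the walk cannot go back along the stretch without creating fresh opportunities to escape.

**Lemma 5.3.** *Suppose that $t_i$ is nice and not reversible, and that $\lambda_i<\tau_n$. Then during $(\lambda_{i-1},\lambda_i)$ the walk enters a new layer that is free for the set $A$ of layers visited by time $\lambda_{i-1}$.*

*Proof.* Write $t=t_i$. By (G1) and (G2), the walks $X$ and $X^{t-12\ell}$ have a common cut before $t-10\ell$. After a translation we may therefore write $H_h=x_h-D_{|h-t|}$. Let $H^-$ be the union of the halos with $h\le t$, and $H^+$ the union of those with $h>t$.

Let $\theta\le\lambda_i$ be the first time from $\lambda_0$ onwards at which the walk is in $H^-$ or in a layer of index at most $t$. Lemma 5.2, at time $\lambda_0$ with $a=t$, shows that $\theta>\lambda_0$. At time $\theta$ with $a=t-3\ell$, it shows that $\bar X_\theta\in H_h$ for some $h\in(t-3\ell,t]$.

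The preceding layer $\bar X_{\theta-1}$ is not in $H^-$. If it is not in $H^+$ either, call it $y$.

Otherwise, (4.3) forces the step at time $\theta$ to go from $x_{t+1}$ to $x_t$, in direction $-\eta_t$. Since $t$ is a gate, the walk is a translate of $X^{t+1}$ from time $\tau_{t+1}$ until this step. As $t$ is not reversible, the walk has already left $x_{t+1}$ in two other directions. By (4.3), the only neighbours of $x_{t+1}$ in $H^-\cup H^+$ are $x_t$ and $x_{t+2}$. So one of those two exits led to a layer outside $H^-\cup H^+$. Call it $y$.

In either case, $y$ is visited before $\lambda_i$ and lies outside all the halos. It is also within distance 1 of $x_h-D$ for some $h\in(t-3\ell,t+1]$.

Let $x_u\in A$. If $|u-t|\le10\ell$, then $y\notin H_u$, so
$$g(x_u-y)\le\frac1{8(1+|u-t|)^2}.$$
If $|u-t|>10\ell$, then $x_u-x_h\notin\mathcal D$ by Lemma 5.2. To see this, use $a=t-7\ell$ at time $\lambda_0$ when $u<t$, and $a=t+1$ at time $\lambda_{i-1}$ when $u>t$. It follows that $x_u-y\notin D$, so $g(x_u-y)\le n^{-2}$.

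Summing gives $\sum_{z\in A}g(z-y)\le1/2$. Thus $y$ is free for $A$. In particular $y\notin A$, so $y$ is first entered after $\lambda_{i-1}$. ∎

*Proof of Proposition 2.2.* By Lemma 2.3, it remains to prove that $f(n)\le n^{-K}$.

Fix a stretch $[s,s+W]$. For $0\le q\le200$, let $\sigma_q$ be the index of the first new layer entered after time $\lambda_{4mq}$, with $\sigma_q=\infty$ if that time is infinite. These are stopping times for $(\mathcal F_j)$. Let $B_q\in\mathcal F_{\sigma_{q+1}}$ be the event that $\sigma_{q+1}\le n$ and at least $m$ of $x_{\sigma_q},\dots,x_{\sigma_{q+1}-1}$ are free for $\{x_0,\dots,x_{\sigma_q-1}\}$.

On $B_q$, at time $\lambda_{4m(q+1)}$ the walk returns to a layer of index less than $\sigma_q$. So no index in $[\sigma_q,\sigma_{q+1})$ is a cut up to $n$. Proposition 3.4 gives $P(B_q\mid\mathcal F_{\sigma_q})\le m^{-K/6}$, and hence
$$P(B_0\cap\dots\cap B_{199})\le n^{-3K}. \tag{5.1}$$

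Suppose that $X$ follows this stretch, that the stretch is good, and that neither $\mathcal C$ nor $\mathcal R$ occurs. Each group then contains at least $2m$ candidates that are nice and not reversible. There are two cases.

- If $\lambda_{800m}<\tau_n$, then every $B_q$ occurs, by Lemma 5.3.
- Otherwise no layer of index at most $s+30\ell$ is visited during $[\lambda_0,\tau_n]$. Choosing gates as in Lemma 5.2, with $a=s$, we obtain $x_n=x_\alpha+x^\alpha_\beta+x^\beta_n$ for a clean interval $[\alpha,\beta]$ of length at least $\ell$.

For fixed $\alpha$ and $\beta$, the second case contributes at most $n^{-2K}$ to $P(|x_n-y|\le1)$, by independence and Lemma 4.3. Sum over $s$, $\alpha$ and $\beta$, and use Lemma 5.1 and (5.1). This gives
$$f(n)\le n^{-2K}+P(\mathcal C)+P(\mathcal R)+n^{1-3K}+n^{2-2K}\le n^{-K}.\qquad∎$$

## 6. Transience and the shape of the trace

The results of Sections 3 and 4 now hold for every $n\ge n_0$. Call a cut *permanent* if it is a cut up to every $n$.

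*Proof of Theorem 1.2.* Let $n\to\infty$ in Lemma 4.1(1). For large $v$, the probability that $X$ has no permanent cut in $(v,2v]$ is at most $v^{-K/8}$. By the Borel–Cantelli lemma there are a.s. infinitely many permanent cuts. After each of them, the walk never returns to an earlier layer. So every layer, and hence every site, is visited finitely often. ∎

*Proof of Theorem 1.4.* Constants $C$ may now depend on the law of the environment.

Call $t\in\mathbb Z$ *perfect* if $t+1$ is a permanent cut of $X^i$ for every $i\le t$. By Lemma 4.2, stationarity and a monotone limit, $t$ is a gate of range $w$ without being perfect with probability at most $2w^{-K/8}$. Taking $w=\lfloor\sqrt u\rfloor$ and using independent gates, we get
$$P(\text{a given interval of length }u\text{ contains no perfect index})\le Cu^{-K/20}. \tag{6.1}$$

Let $\zeta^i_j\in\mathbb Z^d$ be the site at which $X^i$ first enters $x^i_j$. Let $R^i_j$ be the number of distinct sites it has visited by then. Define
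$$\Delta^i_j=(\zeta^i_{j+1}-\zeta^i_j,\ R^i_{j+1}-R^i_j).$$
If $t$ is perfect and $i\le t<j$, then $\Delta^i_j=\Delta^{t+1}_j$. So $\Delta_j=\lim_{i\to-\infty}\Delta^i_j$ exists. It is a stationary function of the marks with indices at most $j$.

Let $t$ be the last perfect index before $j$, and put $\Theta_j=R^{t+1}_{j+1}$. Then $|\Delta_j|\le3\Theta_j$, and likewise $|\Delta^0_j|\le3R_{j+1}$. Lemma 3.2 and the monotonicity of $R_u$ give $\|R_u\|_8\le Cu^{10}$. With (6.1) and Hölder's inequality, this yields
$$\|\Theta_0\|_4<\infty,\qquad\|\Delta_j-\Delta^0_j\|_2\le Cj^{10-K/80}\le Cj^{-2}\quad(j\ge1).$$

Since $\Delta^0_j$ is independent of the marks with negative index,
$$\sum_{j\ge1}\big\|E[\Delta_j\mid\xi_i,\ i<0]-E\Delta_0\big\|_2<\infty .$$
We may therefore use Gordin's decomposition [8]. It writes $\Delta_j-E\Delta_0$ as a stationary ergodic square-integrable martingale difference plus $G_j-G_{j+1}$, where $(G_j)$ is stationary and square-integrable. So the partial sums of $(\Delta_j)$ satisfy the strong law and the functional central limit theorem. The same is true of $(\zeta^0_j,R_j)$, because $\Delta^0_j=\Delta_j$ for all large $j$.

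Write $E\Delta_0=(\bar\zeta,\bar r)$, where $\bar r\ge1$, and set $v=\bar\zeta/\bar r$. Then $R_j/j\to\bar r$ almost surely, and $\zeta^0_j-vR_j$ satisfies a centred invariance principle.

For large $j$, between times $\tau_j$ and $\tau_{j+1}$ the walk stays within distance $2\Theta_j$ of $\zeta^0_j$ and finds at most $\Theta_j$ new sites. Almost surely $\Theta_j=o(\sqrt j)$. Changing time from $j$ to $k=R_j$ gives both limits in the theorem.

Finally, suppose that $\Sigma=0$. Then the martingale part of $\zeta^0_j-vR_j$ vanishes, so this sequence is tight. For large $j$, the layer $x_j$ would then lie in a deterministic set of $O(j)$ points with probability at least $1/2$. This contradicts Proposition 2.2. ∎
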